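\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\sect}[1]{\medskip\noindent{\large\bf #1}\quad}
\newcommand{\stmt}[1]{\medskip\noindent{\large\bf #1:}\ }
\newcommand{\Proof}{\medskip\noindent\underline{Proof:}\quad}
\newcommand{\QED}{\hfill$\Box$}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\SU}{\mathbf{SU}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\begin{center}
{\LARGE On the monodromy of compact\\[2mm] constant mean curvature surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

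\section{Introduction}

In this paper we classify the compact surfaces of constant mean curvature (CMC) and genus at least two in $\R^3$ by their monodromy.

Let $S$ be a closed oriented surface of genus at least two, with fundamental group $\Gamma$. A CMC-immersion turns $S$ into a Riemann surface $M=\Gamma\backslash\D$, where $\D$ is the unit disk. It has an extended frame $F(z,\zeta)$ on $\D$, which depends holomorphically on a spectral parameter $\zeta\in\C^*$. Dorfmeister and Haak \cite[Theorem 3.3]{DH} showed that the deck transformations act on it by
$$
F(\gamma z,\zeta)=\chi(\gamma,\zeta)\,F(z,\zeta)\,k(\gamma,z),
$$
with $k$ diagonal. (Our $\zeta$ is the square of their $\lambda$.) The {\em monodromy} $\chi$ is a holomorphic family of homomorphisms $\Gamma\to\SL(2,\C)$ which is unitary for $|\zeta|=1$. The notion of such a family makes no reference to a metric or a complex structure on $S$.

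The paper \cite{DH} proposes a program for compact surfaces. One fixes $M$, chooses a meromorphic potential in the sense of \cite{DPW}, and imposes conditions which make $\chi$ unitary. These conditions involve the Birkhoff splitting of the unknown frame. For tori there is a classification by spectral data, due to Pinkall and Sterling \cite{PS}, Hitchin \cite{Hi} and Bobenko \cite{Bo}. In higher genus, examples were constructed by Kapouleas \cite{Ka1,Ka2}. The work closest to ours is that of S.~Heller. He proved that the monodromy is irreducible for generic $\zeta$ \cite{He1}. He also reconstructed surfaces, up to dressing, from families of gauge classes of flat connections on a given Riemann surface which have a prescribed pole at $\zeta=0$; see \cite{He2}, and \cite{HH} for the general framework. There, as in constructions by potentials such as \cite{Tr,HHT}, the complex structure and the form of the connections at $\zeta=0$ are part of the input.

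We show that neither is needed. {\em The monodromy alone determines the complex structure, the Hopf differential and the metric. Moreover, a unitary family $\chi$ is the monodromy of a solution of the Gau\ss--Codazzi equations on $S$ if and only if}
\begin{description}
\item[(G)] {\em $\log^+|\tr\chi(\gamma,\zeta)|=o(1/|\zeta|)$ as $\zeta\to0$, for every $\gamma\in\Gamma$, and}
\item[(P)] {\em on some punctured disk $0<|\zeta|<\epsilon$, the representation $\chi(\cdot,\zeta)$ is the holonomy of a complex projective structure on $S$ which depends continuously on $\zeta$.}
\end{description}
The surface closes in $\R^3$ exactly when $\chi=\pm I$ and $\partial_\zeta\chi=0$ at $\zeta=1$. No symmetry is assumed, the umbilics may have any order, and, in contrast to the case of tori, no further datum such as a point of a Jacobian appears.

In Chapter~2 we fix notation, state this result as Theorem~2.4, and check that (G) and (P) are necessary.

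In Chapter~3 we compute the exponential growth rate of $\tr\chi(\gamma,\zeta)$ at $\zeta=0$ for every $\gamma$. It is the intersection number of $\gamma$ with a measured foliation of the Hopf differential (Theorem~3.4). The delicate points are the umbilics, where the potential of the Smyth surfaces serves as a local model. The formula shows that the traces determine the Riemann surface.

Chapter~4 completes the proof of Theorem~2.4. Uniqueness is proved in Section~4.1 and existence in Sections~4.2 and~4.3. Section~4.4 restates the result as a recipe, in which the meromorphic potential is replaced by a germ of a holomorphic curve of holomorphic quadratic differentials.

Chapter~5 applies this to the questions on symmetries raised in \cite{DH}. The symmetry group of a compact CMC-surface is the stabilizer of its monodromy in the mapping class group (Theorem~5.1). All but finitely many members of its associated family are dense in $\R^3$, and their symmetry groups are not closed (Theorem~5.2). Finally, almost no compact Riemann surface carries a conformal CMC-immersion (Proposition~5.3), so that $M$ has to be treated as an unknown.

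Our classification does not produce new examples, since verifying unitarity for given data remains hard. We also do not know how to express (P) through traces alone.

Several ideas come from elsewhere. Growth estimates along curves which avoid the zeros of a quadratic differential are the WKB method; see \cite{GMN}, and \cite{Sc} for nilpotent Higgs fields. Dumas \cite{Du2} studied the growth of the holonomy of projective structures. Projective structures with a $\zeta$-dependent complex structure occur in Fock's treatment of the cosh-Gordon equation \cite{Fo}, and $\zeta$-dependent coordinates were introduced into the DPW method by Traizet \cite{Tr}. The argument of Section~4.1 is a variant of one in \cite{He2}.

\section{CMC-structures and their monodromy}

\sect{2.1} It is convenient to start from the Gau\ss--Codazzi equations and to impose the closing conditions afterwards. We normalize the mean curvature to $H=1$.

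\stmt{Definition} A {\em CMC-structure} on $S$ consists of a complex structure inducing the given orientation, a conformal metric $4e^{2u}|dz|^2$, and a holomorphic quadratic differential $Q\,dz^2$, such that
\begin{equation}
u_{z\bar z}+e^{2u}-|Q|^2e^{-2u}=0.\tag{2.1.1}
\end{equation}
Two CMC-structures are identified if they differ by a diffeomorphism isotopic to the identity.

\medskip
Every CMC-immersion of $S$ with $H=1$ induces a CMC-structure, in which $Q\,dz^2$ is a fixed multiple of the Hopf differential. The structure determines the immersion up to a proper Euclidean motion. The Gau\ss\ curvature is $1-|Q|^2e^{-4u}$, so $Q\not\equiv0$ by the Gau\ss--Bonnet theorem.

We write $M=\Gamma\backslash\D$ and lift the Fuchsian group $\Gamma$ to $\SU(1,1)$. For $\gamma z=(az+b)/(cz+d)$ we put $j=cz+d$ and $k(\gamma,z)=\diag(j/|j|,\,|j|/j)$. Consider
\begin{equation}
\alpha=\mat{\beta}{\zeta^{-1}e^u\,dz-\bar Qe^{-u}\,d\bar z}{Qe^{-u}\,dz-\zeta e^u\,d\bar z}{-\beta},
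\qquad \beta=\tfrac12(u_z\,dz-u_{\bar z}\,d\bar z).\tag{2.1.2}
\end{equation}
The equation $d\alpha+\alpha\wedge\alpha=0$ holds for all $\zeta$ if and only if $Q$ is holomorphic and (2.1.1) holds. The {\em extended frame} is the solution of $F^{-1}dF=\alpha$ with $F(0,\zeta)=I$. It is holomorphic in $\zeta\in\C^*$ and unitary for $|\zeta|=1$.

\sect{2.2} Since $\gamma^*\alpha=k^{-1}\alpha k+k^{-1}dk$ and $k$ is a cocycle, we have
\begin{equation}
F(\gamma z,\zeta)=\chi(\gamma,\zeta)F(z,\zeta)k(\gamma,z),\tag{2.2.1}
\end{equation}
where $\chi(\cdot,\zeta)$ is a homomorphism.

\stmt{Definition} A {\em unitary family} is a map $\chi:\Gamma\times\C^*\to\SL(2,\C)$ which is a homomorphism in the first variable, holomorphic in the second, and $\SU(2)$-valued for $|\zeta|=1$. Two unitary families are {\em equivalent} if
\begin{equation}
\hat\chi(\gamma,\zeta)=\varepsilon(\gamma)\,C(\zeta)\chi(\gamma,\zeta)C(\zeta)^{-1}\tag{2.2.2}
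\end{equation}
for a holomorphic map $C:\C^*\to\mathbf{GL}(2,\C)$ and a homomorphism $\varepsilon:\Gamma\to\{\pm1\}$.

\medskip
Changing the base point or the lift of $\Gamma$ replaces the family in (2.2.1) by an equivalent one. We call its class the {\em monodromy} of the CMC-structure.

Identify $\R^3$ with $\mathbf{su}(2)$, with $|X|^2=4\det X$. For $|\zeta|=1$, Sym's formula $\Psi_\zeta=i\zeta(\partial_\zeta F)F^{-1}$ defines a CMC-immersion of $\D$ with data $(u,\zeta^{-1}Q)$; see \cite{Bo,Tr}. These immersions form the associated family. By (2.2.1), $\Psi_\zeta\circ\gamma=\psi_\zeta(\gamma)\circ\Psi_\zeta$, where $\psi_\zeta(\gamma)$ is the proper Euclidean motion
\begin{equation}
X\longmapsto\chi X\chi^{-1}+i\zeta(\partial_\zeta\chi)\chi^{-1},\qquad\chi=\chi(\gamma,\zeta).\tag{2.2.3}
\end{equation}
Hence $\Psi_1$ descends to $S$ if and only if
\begin{equation}
\chi(\gamma,1)=\pm I,\qquad\partial_\zeta\chi(\gamma,1)=0\qquad\text{for all }\gamma\in\Gamma.\tag{2.2.4}
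\end{equation}
These conditions are invariant under equivalence.

\sect{2.3} A {\em projective structure} on $S$ is given by an orientation preserving local diffeomorphism from the universal cover to $\C P^1$, its developing map, which is equivariant under a homomorphism $\Gamma\to\mathbf{PSL}(2,\C)$, its holonomy. Let $\mathcal P$ be the space of marked projective structures and $\T$ the Teichm\"uller space of $S$. Condition (P) asks for a continuous map $\zeta\mapsto P_\zeta\in\mathcal P$ such that the holonomy of $P_\zeta$ is conjugate to $\chi(\cdot,\zeta)$.

We will use three known facts; for the first two see the survey \cite{Du1}.
\begin{description}
\item[(i)] Holonomies are nonelementary, in particular irreducible. The holonomy map from $\mathcal P$ to the complex manifold of conjugacy classes of nonelementary representations is locally biholomorphic (Hejhal, Earle, Hubbard).
\item[(ii)] The projection $\mathcal P\to\T$ is holomorphic. A neighbourhood of $M=\Gamma\backslash\D$ in $\T$ is parametrized holomorphically by smooth $\Gamma$-invariant Beltrami differentials $\mu$ on $\D$, with $\mu=0$ at $M$. Extend $\mu$ by zero, and let $w^\mu=z+O(1/z)$ solve the Beltrami equation. Then $w^\mu$ is holomorphic in $\mu$, jointly smooth on $\D$, and conjugates $\Gamma$ to a group of M\"obius transformations. The projective structures over $\mu$ correspond to the invariant holomorphic quadratic differentials $q\,dw^2$ on $w^\mu(\D)$. The developing map is the ratio of two independent solutions of $\psi''=q\psi$. Along a holomorphic curve in $\mathcal P$, the function $q$ is jointly holomorphic in $w$ and the parameter.
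\item[(iii)] $\T$ is biholomorphic to a bounded domain and carries a continuous plurisubharmonic function $\varphi<0$ whose sublevel sets $\{\varphi\le-c\}$, $c>0$, are compact \cite{Kr}.
\end{description}

\stmt{Lemma} {\em The monodromy of a CMC-structure satisfies {\rm(G)} and {\rm(P)}.}

\Proof Let $\lambda^2=\zeta$. Conjugating $\alpha$ by $\diag(\lambda^{1/2},\lambda^{-1/2})$ makes all its entries $O(1/|\lambda|)$ on compact sets. Gronwall's inequality gives $\log^+|\tr\chi(\gamma,\zeta)|=O(|\zeta|^{-1/2})$, which implies (G).

The second column of $F$ defines a map $\D\to\C P^1$. It is equivariant under $\chi(\cdot,\zeta)$ because $k$ is diagonal. Its differential is a nonzero multiple of the upper right entry of $\alpha$, that is, of $dz-\zeta\bar Qe^{-2u}d\bar z$. The function $|Q|e^{-2u}$ is defined on $M$ and hence bounded. So for small $\zeta$ our map is a developing map, and it depends continuously on $\zeta$. \QED

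\sect{2.4} The main result is the following.

\stmt{Theorem} {\em Let $S$ be a closed oriented surface of genus at least two. The monodromy defines a bijection between the CMC-structures on $S$ and the equivalence classes of unitary families which satisfy {\rm(G)} and {\rm(P)}. The CMC-immersions $S\to\R^3$ with $H=1$, up to proper Euclidean motions and reparametrizations isotopic to the identity, correspond to the classes which also satisfy {\rm(2.2.4)}.}

\stmt{Remark} The first statement covers other closing conditions as well. For example, $\chi(\gamma,1)=\pm I$ describes periodic surfaces in $\R^3$ with quotient $S$. The condition $\chi(\gamma,1)=\chi(\gamma,-1)=\pm I$ describes the minimal immersions $F(\cdot,1)F(\cdot,-1)^{-1}$ of $S$ into the three-sphere.

\section{Growth of the monodromy}

\sect{3.1} We begin with an estimate for linear systems. Here $\|E\|$ is the largest modulus of an entry of $E$.

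\stmt{Lemma} {\em Let $T'=T\,(\diag(\omega,-\omega)+E)$ on $[0,\ell]$, with $T(0)=I$. Assume $\re\omega>0$ and $\|E\|\le\delta\re\omega$, where $0<\delta\le\frac16$. Then
$$
T(\ell)=\tau\mat{1}{b}{a}{ab+\eta},
$$
where}
$$
|a|,|b|\le\delta,\qquad
\Big|\log|\tau|-\int\re\omega\Big|\le2\int\|E\|,\qquad
|\eta|\le\exp\Big(-\int\re\omega\Big).
$$

\Proof Let $(y_1,y_2)$ be the first row of $T$. The quotient $r=y_2/y_1$ starts at $0$ and satisfies
$$
r'=(-2\omega+E_{22}-E_{11})\,r+E_{12}-E_{21}r^2.
$$
Where $|r|=\delta$ we get $|r|'\le\delta(-1+2\delta+\delta^2)\re\omega<0$. Hence $|r|\le\delta$ throughout, which bounds $b$. The estimate for $\tau=y_1(\ell)$ follows from $y_1'/y_1=\omega+E_{11}+E_{21}r$.

The transpose of $T(\ell-x)^{-1}T(\ell)$ solves a system of the same kind in $x$, which bounds $a$. Finally, $\eta=\det T(\ell)/\tau^2$ and $|\det T(\ell)|\le\exp(2\int\|E\|)$. Therefore $\log|\eta|\le-2\int\re\omega+6\int\|E\|\le-\int\re\omega$. \QED

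\sect{3.2} Fix a CMC-structure, let $\lambda^2=\zeta$, and put
$$
Y=F\,\diag(\lambda^{-1/2}e^{u/2},\ \lambda^{1/2}e^{-u/2}).
$$
Then $Y(\gamma z)=\chi(\gamma)Y(z)\diag(j,1/j)$, and
\begin{equation}
Y^{-1}dY=\lambda^{-1}\mat01Q0dz+\mat{u_z\,dz}{-\lambda\bar Qe^{-2u}\,d\bar z}{-\lambda e^{2u}\,d\bar z}{-u_z\,dz}.\tag{3.2.1}
\end{equation}
Thus the rows $y=(y_1,y_2)$ of $Y$ are the parallel sections of a flat connection on $K_M^{1/2}\oplus K_M^{-1/2}$, where $K_M$ is the canonical bundle. This connection has the form (3.2.1) in every holomorphic coordinate. Given a path and frames at its ends, we define the {\em transfer matrix} $T$ by $y(\text{end})=y(\text{start})\,T$. For a closed path freely homotopic to $\gamma$, its trace is $\pm\tr\chi(\gamma,\zeta)$.

We recall some facts on the flat metric $|Q||dz|^2$; see \cite{St,DLR}. Every $\gamma\neq1$ is freely homotopic to a closed geodesic. This geodesic either avoids the zeros of $Q$, or it is a chain of straight segments joining zeros, called saddle connections. In the second case consecutive segments meet at angles of at least $\pi$ on both sides. For every $\theta$ the geodesic minimizes
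$$
\int\big|\re\big(e^{-i\theta}\sqrt Q\,dz\big)\big|
$$
in its free homotopy class. The minimum $i_\theta(\gamma)$ is the intersection number of $\gamma$ with the vertical measured foliation of $e^{-2i\theta}Q\,dz^2$.

\sect{3.3} The local model at a zero of order $m$ will be
\begin{equation}
dy=y\;e^{-i\theta}\mat01{w^m}0dw.\tag{3.3.1}
\end{equation}
This is the potential of a Smyth surface \cite[Section 5.1]{DH}. The solutions are $y=(e^{i\theta}\psi',\psi)$ with $\psi''=e^{-2i\theta}w^m\psi$. The rays on which $\re(e^{-i\theta}w^{(m+2)/2})=0$ divide the plane into $m+2$ open sectors. Each has angle $\pi$ in the metric $|w|^m|dw|^2$.

\stmt{Lemma} {\em On a ray from the origin inside one of these sectors, the solutions of {\rm(3.3.1)} which tend to zero at infinity form a line. Rays in different sectors give different lines.}

\Proof After a rotation of $w$ the scalar equation is $\psi''=w^m\psi$. Put $\nu=1/(m+2)$. The entire solution
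$$
\psi_0(w)=w^{1/2}K_\nu\big(2\nu w^{1/(2\nu)}\big),
$$
where $K_\nu$ is the modified Bessel function, decays exponentially with its derivative on every ray in $|\arg w|<\pi\nu$. Since $K_\nu$ is a nonzero multiple of $I_{-\nu}-I_\nu$, both $\psi_0(0)$ and $\psi_0'(0)$ are nonzero.

The solution $\psi_l(w)=\psi_0(e^{-2\pi il\nu}w)$ decays in the $l$-th sector. The numbers $\psi_l'(0)/\psi_l(0)$, $l=0,\dots,m+1$, are distinct. Finally, two solutions of (3.3.1) which tend to zero on the same ray have Wronskian zero. \QED

\sect{3.4} We can now determine the growth of all traces.

\stmt{Theorem} {\em Let $\chi$ be the monodromy of a CMC-structure and let $\gamma\neq1$. For all but finitely many $\theta\in\R/\pi\mathbb Z$ we have $i_\theta(\gamma)>0$ and}
\begin{equation}
\log\big|\tr\chi(\gamma,t^2e^{2i\theta})\big|=\frac{i_\theta(\gamma)}t+O\Big(\log\frac1t\Big)\qquad(t\searrow0).\tag{3.4.1}
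\end{equation}

\Proof Represent $\gamma$ by a geodesic. We exclude the finitely many $\theta$ for which $\re(e^{-i\theta}\sqrt Q\,dz)$ vanishes on one of its segments, and put $\lambda=te^{i\theta}$.

{\em Step 1: straight segments.} Along a segment $\sigma$ choose a coordinate $x$ with $Q\,dz^2=dx^2$ and $\re(e^{-i\theta}dx)>0$. Parametrize $\sigma$ by flat arc length, and express $y$ in the basis $(1,1)$, $(1,-1)$. Then (3.2.1) becomes a system as in Lemma~3.1. Here $\re\omega=c_\sigma/t$ with a constant $c_\sigma>0$, and $E$ comes from the second matrix in (3.2.1). The sum of the integrals of $\re\omega$ over all segments is $i_\theta(\gamma)/t$.

If the geodesic avoids the zeros, then $E=O(1)$, and $x$ changes by a translation when we go once around. Lemma~3.1 with $\delta=O(t)$ gives the trace $\pm\tau(1+o(1))$, and (3.4.1) follows.

Now let $\sigma$ be a saddle connection, and let $\varrho$ be the flat distance to its ends, measured along $\sigma$. Near a zero of order $m$, the function $e^{2u}$, taken in the coordinate $x$, is a smooth positive function times $|x|^{-2m/(m+2)}$. Hence $u_x=O(1/\varrho)$, $e^{2u}=O(1/\varrho^2)$ and $e^{-2u}=O(1)$, so that
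$$
E=O(1/\varrho+t/\varrho^2).
$$
Fix a large number $R$. On the part $\varrho\ge Rt$, Lemma~3.1 applies with $\delta=O(1/R)$, and $\int\|E\|=O(\log\frac1t)$. The transfer matrix of this part is therefore
\begin{equation}
T=\tau\left[\binom1a(1,b)+o(1)\right],\qquad|a|,|b|=O(1/R),\tag{3.4.2}
\end{equation}
where $\log|\tau|=c_\sigma\,\text{length}(\sigma)/t+O(\log\frac1t)$.

{\em Step 2: zeros.} At a zero of order $m$ choose a coordinate $z$ in which the differential is $z^mdz^2$. Put $s=t^{2/(m+2)}$ and $w=z/s$. Write (3.2.1) in the coordinate $w$, and multiply $Y$ on the right by $\diag(t^{-1/2},t^{1/2})$. We call the result the {\em rescaled frame} at this zero. In it the connection is (3.3.1) up to an error $O(s)$, uniformly for bounded $w$.

The rescaled frame differs from the frame of the coordinate $x$ by $\diag(w^{m/4},w^{-m/4})$, up to a constant factor. Also, $\varrho=Rt$ corresponds to a value of $w$ which does not depend on $t$. So for fixed $R$ the transfer matrices $N^-$ and $N^+$ of the initial and terminal pieces $\varrho\le Rt$ converge, as $t\to0$, to the corresponding invertible matrices of the model.

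Let $B=N^-TN^+$ be the transfer matrix of all of $\sigma$ between the rescaled frames at its ends. It has determinant one and does not depend on $R$. By (3.4.2),
\begin{equation}
\log\|B\|=c_\sigma\,\text{length}(\sigma)/t+O\Big(\log\frac1t\Big),\tag{3.4.3}
\end{equation}
and every limit of $B/\|B\|$ along a sequence $t\to0$ has rank one. Write such a limit as $\mathbf c\,\mathbf r$, with a column $\mathbf c$ and a row $\mathbf r$.

Consider the model at the terminal zero, and its solution with value $\mathbf r$ at $w=0$. By (3.4.2), for every large $R$, its coordinates at flat distance $R$ on the ray of $\sigma$ are proportional to $(1,b)$ with $b=O(1/R)$. In these coordinates the model is a system as in Lemma~3.1, with $\re\omega=c_\sigma$ and $E=O(1/R)$. Hence the first coordinate grows exponentially in the direction of the zero, and the solution decays exponentially in the opposite direction. Thus $\mathbf r$ spans the line of Lemma~3.3 for the ray along which $\sigma$ arrives.

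The transfer matrix of $\sigma$ with reversed orientation is the adjugate of $B$. The rows of the adjugate of $\mathbf c\,\mathbf r$ span the line $\{y:y\,\mathbf c=0\}$. So the same argument shows that this is the line of Lemma~3.3 for the ray along which $\sigma$ leaves its initial zero.

{\em Step 3: the product.} Let $B_1,\dots,B_n$ belong to the successive saddle connections of the geodesic. Every sequence $t\to0$ has a subsequence along which each $B_l/\|B_l\|$ converges to some $\mathbf c_l\mathbf r_l$. Then
$$
\frac{\tr(B_1\cdots B_n)}{\|B_1\|\cdots\|B_n\|}\longrightarrow\prod_{l\bmod n}\mathbf r_l\,\mathbf c_{l+1}.
$$
Consecutive segments meet at angles of at least $\pi$ on both sides, so they lie in different open sectors. By Step~2 and Lemma~3.3 every factor $\mathbf r_l\mathbf c_{l+1}$ is nonzero. The quotient on the left is therefore bounded away from zero for small $t$, and (3.4.1) follows from (3.4.3). \QED

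\stmt{Corollary} {\em
\begin{description}
\item[a)] For $\gamma\neq1$ the function $\tr\chi(\gamma,\cdot)$ is not constant. The representation $\chi(\cdot,\zeta)$ is irreducible for all but finitely many $\zeta$ on the unit circle.
\item[b)] If the monodromies of two CMC-structures have the same traces up to sign, then their complex structures and quadratic differentials agree up to isotopy.
\end{description}}

\Proof a) The first claim is immediate. For the second, note that a commutator $\gamma\neq1$ has trace $2$ in every reducible representation.

b) By (3.4.1), for each $\gamma$ the two functions $\theta\mapsto i_\theta(\gamma)$ agree outside a finite set. Being continuous, they agree everywhere. Measured foliations are determined by their intersection numbers. Taking $\theta=0$ and $\theta=\pi/2$, we see that the two differentials have the same vertical and the same horizontal measured foliation. These two foliations determine the marked Riemann surface and the differential \cite[Theorem 3.1]{GM}. \QED

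\section{Recovering the surface}

\sect{4.1} We first prove the injectivity in Theorem~2.4.

\stmt{Theorem} {\em Two CMC-structures on $S$ with equivalent monodromies are equal.}

\Proof By Corollary~3.4 we may assume that both live on the same marked surface $M=\Gamma\backslash\D$, and we use the same lift of $\Gamma$ for both. We distinguish the second structure by a hat. Let $C$ and $\varepsilon$ be as in (2.2.2).

For $|\zeta|=1$ both families are unitary, so $C^*C$ commutes with $\chi$. By Corollary~3.4 and continuity, $C^*C$ is scalar on the whole circle. With $\zeta=\lambda^2$, the function $\det C$ has a holomorphic square root on $\lambda\in\C^*$. Put
$$
G(z,\lambda)=(\det C)^{-1/2}\,\hat F^{-1}CF.
$$
Then $\det G=1$, the matrix $G$ is unitary for $|\lambda|=1$, and
\begin{equation}
G(\gamma z)=\varepsilon(\gamma)\,k^{-1}G(z)k,\qquad dG=G\alpha-\hat\alpha G.\tag{4.1.1}
\end{equation}

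We claim that $G$ stays bounded as $\lambda\to0$. The $d\bar z$-part of (4.1.1) is an elliptic system on a bundle over the compact surface $M$, and its coefficients are smooth up to $\zeta=0$. If the claim fails, then elliptic estimates give a sequence $\lambda\to0$ along which $\|G\|_{L^2}\to\infty$ and $G/\|G\|_{L^2}$ converges smoothly to some
$$
G_0=\mat abcd\not\equiv0,\qquad\det G_0=0.
$$
Multiplying the $dz$-part of (4.1.1) by $\zeta$ and passing to the limit, we get
\begin{equation}
c=0,\qquad ae^u=de^{\hat u}.\tag{4.1.2}
\end{equation}
Since $ad=0$, this forces $a=d=0$. The $d\bar z$-part now reads $b_{\bar z}=\frac12(u+\hat u)_{\bar z}\,b$. So $h=be^{-(u+\hat u)/2}$ is holomorphic, and by (4.1.1) it satisfies $h(\gamma z)=\varepsilon(\gamma)\gamma'(z)h(z)$. Thus $h^2$ is a holomorphic section of $K_M^{-2}$. This bundle has negative degree, so $h=0$ and $G_0=0$. The contradiction proves the claim.

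Hence $G$ extends holomorphically to $\lambda=0$. Being unitary on the unit circle, it extends by reflection to $\lambda=\infty$, and so it does not depend on $\lambda$. Comparing the coefficients of $\zeta^{-1}$ in (4.1.1) shows that the entries of $G$ satisfy (4.1.2). A unitary triangular matrix is diagonal, with entries of modulus one. Therefore $u=\hat u$ and $G=\pm I$. Now (4.1.1) gives $\alpha=\hat\alpha$. \QED

\sect{4.2} For the surjectivity, let $\chi$ be a unitary family satisfying (G) and (P). Let $P_\zeta$ be the projective structures given by (P), and let $M_\zeta\in\T$ be the underlying Riemann surfaces. By fact (i) of Section~2.3, $P_\zeta$ and $M_\zeta$ depend holomorphically on $\zeta$.

\stmt{Lemma} {\em The map $\zeta\mapsto M_\zeta$ extends holomorphically to $\zeta=0$, with values in $\T$.}

\Proof With $\varphi$ as in fact (iii), the function $\varphi(M_\zeta)$ is negative and subharmonic on a punctured disk. It therefore extends subharmonically across the puncture. Inside a small circle it is bounded above by its maximum on that circle, which is negative. Thus $M_\zeta$ stays in a compact subset of the bounded domain $\T$, and Riemann's extension theorem applies. \QED

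\medskip
Write $M_0=\Gamma\backslash\D$. After shrinking $\epsilon$, fact (ii) provides maps $w_\zeta$ with $w_0=\mathrm{id}$, and M\"obius transformations $\gamma_\zeta=w_\zeta\gamma w_\zeta^{-1}$. Both are holomorphic in $|\zeta|<\epsilon$. A lift of $\Gamma$ to $\SU(1,1)$ continues to lifts $\gamma_\zeta=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL(2,\C)$. For $\zeta\neq0$, the structure $P_\zeta$ is given by a differential $q_\zeta\,dw^2$.

Let $\psi$ be a column of two independent solutions of $\psi''=q_\zeta\psi$. Then $\psi(\gamma_\zeta w)=A(\gamma)\psi(w)/j$, where $j=cw+d$ and $A$ is a lift of the holonomy to $\SL(2,\C)$. For any $t\neq0$, the matrix $\Phi_t$ with columns $t\psi'$ and $\psi$ therefore satisfies
\begin{equation}
\Phi_t^{-1}d\Phi_t=\mat0{t^{-1}}{t\,q_\zeta}0dw,\qquad
\Phi_t(\gamma_\zeta w)=A(\gamma)\,\Phi_t(w)\mat j0{-ct}{1/j}.\tag{4.2.1}
\end{equation}

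\stmt{Proposition} {\em The function $\zeta q_\zeta$ extends holomorphically to $\zeta=0$.}

\Proof Let $\|q_\zeta\|$ be the maximum of $|q_\zeta\circ w_\zeta|$ on a compact set which contains a fundamental domain of $\Gamma$ in its interior. By invariance, $q_\zeta$ is bounded on every compact subset of $\D$ by a constant times $\|q_\zeta\|$, for small $\zeta$. So it suffices to prove $\|q_\zeta\|=o(|\zeta|^{-2})$.

Otherwise there are $\zeta_n\to0$ for which $t_n=\|q_{\zeta_n}\|^{-1/2}$ is $O(|\zeta_n|)$. After passing to a subsequence, $q_n=t_n^2q_{\zeta_n}$ converges locally uniformly to a holomorphic quadratic differential $q\not\equiv0$ on $M_0$. By Masur's theorem \cite{Ma}, the directions of the closed geodesics of $q$ which avoid its zeros are dense. Choose such a geodesic on which $\re(\sqrt q\,dz)>0$ for a branch of the root. Lift it to a path from a point $z_0$ to $\gamma z_0$.

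Consider (4.2.1) with $t=t_n$ along the image of this path under $w_{\zeta_n}$, and express the rows in the basis $(\sqrt{q_n},\pm1)$. We obtain a system as in Lemma~3.1, with $E=O(1)$ and $\re\omega\ge c_0/t_n$ for some $c_0>0$. Its transfer matrix is $\tau_n(\diag(1,0)+o(1))$, where $\log|\tau_n|\ge c_1/t_n$ with $c_1>0$.

At the ends of the path we have $\sqrt{q_n}(\gamma_{\zeta_n}w)=j^2\sqrt{q_n}(w)$. Hence the last matrix in (4.2.1), expressed in our bases at the two ends, converges to a nonzero scalar matrix. It follows that
$$
\log|\tr\chi(\gamma,\zeta_n)|=\log|\tr A(\gamma)|\ge c_1/t_n-O(1).
$$
Since $t_n=O(|\zeta_n|)$, this contradicts (G). \QED

\sect{4.3} We will use the Iwasawa decomposition on a circle of radius $r<1$ \cite{Mc,BP}. Every smooth loop $\{|\zeta|=r\}\to\SL(2,\C)$ is uniquely a product $FB$ with the following properties. The factor $F$ extends holomorphically to $r<|\zeta|<1/r$ and is unitary for $|\zeta|=1$. The factor $B$ extends holomorphically to $|\zeta|<r$, and $B(0)$ is upper triangular with positive diagonal entries. Both factors depend smoothly on the loop.

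\stmt{Theorem} {\em Every unitary family which satisfies {\rm(G)} and {\rm(P)} is the monodromy of a CMC-structure.}

\Proof For $0<|\zeta|<\epsilon$, let $\Phi$ be the solution of (4.2.1) with $t=\zeta$ which equals $I$ at $w_\zeta(0)$. Then $\Phi$ and $A(\gamma,\zeta)$ are holomorphic in $\zeta$.

We first replace $A$ by $\chi$. For each $\zeta$ there is a homomorphism $\varepsilon:\Gamma\to\{\pm1\}$ such that $A(\cdot,\zeta)$ is conjugate to $\varepsilon\chi(\cdot,\zeta)$. There are only finitely many such $\varepsilon$. By the identity theorem, one of them satisfies $\tr A=\varepsilon\tr\chi$ for all $\gamma$ and $\zeta$, and we replace $\chi$ by $\varepsilon\chi$. Both representations are irreducible, so their intertwiners form a holomorphic line bundle on the punctured disk. This bundle is trivial. Hence $CAC^{-1}=\chi$ with $C(\zeta)$ holomorphic and invertible.

If $\det C$ has odd winding number, we multiply $C$ on the left by $\diag(\zeta,1)$ and conjugate $\chi$ by this matrix. This gives an equivalent unitary family. Dividing $C$ by a square root of its determinant, we may assume $\det C=1$.

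Put $\Xi(z,\zeta)=C(\zeta)\Phi(w_\zeta(z),\zeta)$. By (4.2.1),
\begin{equation}
\Xi^{-1}d\Xi=\mat0{\zeta^{-1}}{\zeta q_\zeta}0dw_\zeta,\qquad
\Xi(\gamma z,\zeta)=\chi(\gamma,\zeta)\,\Xi(z,\zeta)\mat j0{-c\zeta}{1/j}.\tag{4.3.1}
\end{equation}
Fix $r<\min(\epsilon,1)$ and decompose $\Xi=FB$ on $|\zeta|=r$. The formula $F=\Xi B^{-1}$ and reflection in the unit circle extend $F$ holomorphically to $\C^*$. The last matrix in (4.3.1) is holomorphic in $|\zeta|<\epsilon$, and at $\zeta=0$ it is $k(\gamma,z)$ times a positive diagonal matrix. Uniqueness of the decomposition therefore gives
\begin{equation}
F(\gamma z,\zeta)=\chi(\gamma,\zeta)F(z,\zeta)k(\gamma,z).\tag{4.3.2}
\end{equation}

Now consider
$$
\alpha=F^{-1}dF=B\,(\Xi^{-1}d\Xi)\,B^{-1}-dB\,B^{-1}.
$$
By Proposition~4.2 and $dw_0=dz$, it has a simple pole at $\zeta=0$. The residue is $\left(\begin{smallmatrix}0&e^u\\0&0\end{smallmatrix}\right)dz$, where $e^{u/2}$ is the upper left entry of $B(z,0)$. Since $\alpha$ is $\mathbf{su}(2)$-valued on the unit circle, it must have the form
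$$
\alpha=\mat{\beta}{\zeta^{-1}e^u\,dz-\bar\eta}{\eta-\zeta e^u\,d\bar z}{-\beta},
$$
where the one-forms $\beta=-\bar\beta$ and $\eta$ do not depend on $\zeta$. The coefficient of $\zeta^{-1}$ in $d\alpha+\alpha\wedge\alpha=0$ gives
$$
\eta\wedge dz=0,\qquad(du+2\beta)\wedge dz=0.
$$
Writing $\eta=Qe^{-u}dz$, we see that $\alpha$ has exactly the form (2.1.2). So $Q$ is holomorphic and (2.1.1) holds.

By (4.3.2), $\gamma^*\alpha=k^{-1}\alpha k+k^{-1}dk$. This says that $e^{2u}|dz|^2$ and $Q\,dz^2$ are $\Gamma$-invariant. They define a CMC-structure on $M_0$ with extended frame $F(0,\zeta)^{-1}F(z,\zeta)$, and its monodromy is equivalent to $\chi$. \QED

\medskip
Theorem~2.4 now follows from Lemma~2.3, Theorems~4.1 and~4.3, and (2.2.4).

\sect{4.4} We summarize the construction as a counterpart to the recipe in \cite[Section 4.4]{DH}.

Choose a germ at $\zeta=0$ of a holomorphic curve $\zeta\mapsto(M_\zeta,Q_\zeta)$, where $M_\zeta\in\T$ and $Q_\zeta$ is a holomorphic quadratic differential on $M_\zeta$. Consider the equation
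$$
\psi''=\zeta^{-1}Q_\zeta\,\psi
$$
in the coordinate $w_\zeta$. Its monodromy satisfies (P) by construction and (G) by Gronwall's inequality. {\em If, for small $\zeta\neq0$, this monodromy is conjugate to a unitary family satisfying {\rm(2.2.4)}, then $M_0$ carries a conformal CMC-immersion into $\R^3$. Every compact CMC-surface of genus at least two arises in this way.} The last assertion follows by applying Sections~4.2 and~4.3 to the monodromy of the given surface, and then using Theorem~4.1.

The differentials $Q_\zeta$ have no poles, and the conditions on them involve no Birkhoff splitting.

\section{Three applications}

\sect{5.1} Let $f:M\to\R^3$ be a compact CMC-surface. Following \cite{DH}, let $\Aut_fM$ be the group of biholomorphic maps $h$ of $M$ such that $f\circ h$ and $f$ differ by a proper Euclidean motion. These are the orientation preserving isometries with $h^*(Q\,dz^2)=Q\,dz^2$ \cite[Lemma 2.6]{DH}. The mapping class group of $S$ acts on equivalence classes of unitary families through its outer action on $\Gamma$.

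\stmt{Theorem} {\em Let $\chi$ be the monodromy of a CMC-structure, let $h$ be an orientation preserving diffeomorphism of $S$, and let $\vartheta\in\R$. The following are equivalent:
\begin{description}
\item[1.] $h$ is isotopic to an isometry which multiplies $Q\,dz^2$ by $e^{i\vartheta}$.
\item[2.] The families $\chi(h_*\gamma,\zeta)$ and $\chi(\gamma,e^{-i\vartheta}\zeta)$ are equivalent.
\end{description}
In particular, for a compact CMC-surface of genus at least two, $\Aut_fM$ is isomorphic to the stabilizer of its monodromy in the mapping class group.}

\Proof The first family in 2.\ is the monodromy of the structure pulled back by $h$. Conjugating (2.1.2) by $\diag(e^{i\vartheta/2},e^{-i\vartheta/2})$ shows that the second is the monodromy of $(M,u,e^{i\vartheta}Q)$. The equivalence now follows from Theorem~4.1. For the last claim take $\vartheta=0$, and recall that $\Aut M$ injects into the mapping class group. \QED

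\sect{5.2} Let $\Aut\Psi_\zeta(\D)$ be the group of proper Euclidean motions which preserve the image of $\Psi_\zeta$. Let $\Ker\psi_\zeta$ be the group of automorphisms $h$ of $\D$ with $\Psi_\zeta\circ h=\Psi_\zeta$.

In \cite[Section 2.13]{DH} the group $\Aut\Psi_\zeta(\D)$ is shown to be closed if the image is {\em admissible}, that is, closed in a neighbourhood of one of its points. It is left open there whether admissibility persists along the associated family, and how $\Ker\psi_\zeta$ depends on $\zeta$. For compact surfaces of higher genus we get the following answer.

\stmt{Theorem} {\em Let $\Psi_\zeta$, $|\zeta|=1$, be the associated family of a CMC-structure on $S$.
\begin{description}
\item[a)] For all but countably many $\zeta$, the group $\Ker\psi_\zeta$ is trivial.
\item[b)] For all but finitely many $\zeta$, the group $\psi_\zeta(\Gamma)$ is dense in the group of proper Euclidean motions. For these $\zeta$ the surface $\Psi_\zeta(\D)$ is dense in $\R^3$ and not admissible, and $\Aut\Psi_\zeta(\D)$ is not closed.
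\end{description}}

\Proof a) By Corollary~3.4, outside a countable set of $\zeta$ we have $\chi(\gamma,\zeta)\neq\pm I$ for all $\gamma\neq1$. Then $\Gamma\cap\Ker\psi_\zeta$ is trivial.

The orientation preserving isometries of the metric on $\D$ form a closed subgroup of $\Aut\D$. They preserve the curvature, and hence the infinite discrete set of zeros of $Q$. So this group is discrete, and it contains the cocompact group $\Gamma$ with finite index. Every element of $\Ker\psi_\zeta$ therefore has finite order, and thus a fixed point. As $\Psi_\zeta$ is locally injective, such an element is the identity.

b) Choose noncommuting $\gamma_1,\gamma_2\in\Gamma$. The commutator $\gamma$ of $\gamma_1^{60}$ and $\gamma_2^{60}$ is nontrivial. By Corollary~3.4, for all but finitely many $\zeta$ on the circle,
$$
\tr\chi(\gamma,\zeta)\neq\pm2\qquad\text{and}\qquad\partial_\zeta\tr\chi(\gamma,\zeta)\neq0.
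$$
Fix such a $\zeta$, and let $\mathcal G$ be the closure of $\psi_\zeta(\Gamma)$.

In a proper closed subgroup of $\SO(3)$ all sixtieth powers commute. So the rotational parts of $\mathcal G$ are dense in $\SO(3)$. Furthermore, $\mathcal G$ has no fixed point. Indeed, a fixed point $X$ would give $i\zeta\partial_\zeta\chi=X\chi-\chi X$ by (2.2.3), and hence $\partial_\zeta\tr\chi=0$.

The translations in the Lie algebra $\mathfrak g$ of $\mathcal G$ form a subspace of $\R^3$ which is invariant under all rotations. Suppose this subspace is zero. Then $\mathfrak g$ projects isomorphically onto an ideal of $\mathbf{so}(3)$. If $\mathfrak g=0$, then $\mathcal G$ is discrete, hence virtually abelian by Bieberbach's theorem, which contradicts the density of its rotational parts. If $\mathfrak g\cong\mathbf{so}(3)$, then the identity component of $\mathcal G$ is compact and has a unique fixed point, which is then fixed by $\mathcal G$. Both cases are impossible. So $\mathcal G$ contains all translations, and therefore all proper motions.

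The set $\Psi_\zeta(\D)$ is invariant under $\psi_\zeta(\Gamma)$, hence dense. It has measure zero, so it is neither closed in any open set nor invariant under all motions. The remaining claims follow. \QED

\stmt{Remark} In genus at least two, part b) sharpens the known fact \cite{LT} that only finitely many members of the associated family descend to $S$.

\sect{5.3} The last result explains why the Riemann surface should not be fixed in advance. Its proof is independent of the preceding chapters, and the statement may be familiar to experts.

\stmt{Proposition} {\em The set of marked Riemann surfaces which admit a conformal immersion into $\R^3$ with nonzero constant mean curvature has measure zero in $\T$.}

\Proof Let $f:S\to\R^3$ have $H=1$, normal $N$ and Jacobi operator $L=\Delta+|A|^2$. Let $v\in\Ker L$. We have $L1=|A|^2$, and $L\langle f,N\rangle$ is a nonzero constant. By self-adjointness, $\int v|A|^2=\int v=0$. Since $|A|^2-2=2|Q|^2e^{-4u}$, this gives
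$$
\int v\,|Q|^2e^{-2u}\,dx\,dy=0.
$$
The normal variation $vN$ changes the complex structure by a constant multiple of the Beltrami differential $v\bar Qe^{-2u}$. So all tangent vectors of $\T$ which come from Jacobi fields are annihilated by the nonzero cotangent vector $Q\,dz^2$.

Let $n=\dim\Ker L$. Let $\mathcal H(v)$ be the mean curvature of $f+vN$ minus one, for small $v\in C^{2,1/2}(S)$. Let $\Pi$ be a projection onto the range of $d\mathcal H_0$. Near $0$, the set $Z=\{\Pi\mathcal H=0\}$ is a smooth $n$-manifold which contains all zeros of $\mathcal H$. Taking the induced complex structure defines a smooth map $Z\to\T$.

At a zero $v$ of $\mathcal H$ we have $\Ker d\mathcal H_v\subset T_vZ$, with equality if the nullity at $v$ is again $n$. By the first paragraph, every such $v$ is a critical point of $Z\to\T$. By Sard's theorem their images form a null set.

Immersions close to $f$ are normal graphs over $f$, up to reparametrization. The space of smooth immersions is second countable, so for each $n$ countably many of these neighbourhoods cover the CMC-immersions of nullity $n$. Taking the union over $n$ finishes the proof. \QED

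\end{document}
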